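\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\orb}{\chi_{\mathrm{orb}}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Tr}{\mathrm{Tr}}

\begin{document}
\title[Free Mutual Information beyond Two Projections]{Free Mutual Information and Orbital Free Entropy \\ beyond Two Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two projections form the only non-trivial case in which $i^*=-\orb$ holds in every relative position. For any other tuple of non-trivial, finitely generated, $R^\omega$-embeddable algebras, for instance three projections of trace $1/2$, $i^*$ can be arbitrarily small while $-\orb$ is finite and arbitrarily large. The inequality $i^*\le-\orb$ always holds.
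\end{abstract}

\section{Introduction}

Voiculescu's free mutual information $i^*$ \cite{V6} is the integral of a Fisher information along the liberation process. The orbital free entropy $\orb$ of Hiai, Miyamoto and Ueda \cite{HMU},\cite{U14} measures the set of unitaries that bring given matrices into a prescribed joint distribution. It has been conjectured that $i^*=-\orb$. For two projections a heuristic argument was given by Hiai and Ueda \cite{HU}, and a proof under extra assumptions by Collins and Kemp \cite{CK}. Izumi and Ueda \cite{IU} settled the case where both traces are $1/2$, and Hamdi \cite{H1},\cite{H2} the case of arbitrary traces. According to Ueda's recent account \cite{U26}, this is the only case in which the problem has been solved. For the two free entropies, the inequality $\chi\le\chi^*$ is due to Biane, Capitaine and Guionnet \cite{BCG} (see also Jekel and Pi \cite{JP}), and an example with $-\infty<\chi<\chi^*$ was recently found by OpenAI \cite{OAI} (see also Jekel \cite{J}). That example needs a very large number of variables, and it concerns semicircular perturbation rather than liberation.

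Here we determine exactly how far the theorem of Izumi--Ueda and Hamdi extends. Let $A_1,\dots,A_n$, $n\ge2$, be finitely generated, $R^\omega$-embeddable tracial von Neumann algebras different from $\C$. We prove that $i^*\le-\orb$ in every relative position. We then prove that, unless $n=2$ and $\dim A_1=\dim A_2=2$, there are relative positions with
\[
i^*\le C\,\frac{\log k}{k},\qquad c\log k\le-\orb\le C\log k
\]
for arbitrarily large $k$ (Theorem \ref{T-main}). Thus the conjecture fails already for three projections, and for the pair $\C^2,\C^3$, whatever the traces are.

The examples are small perturbations of the free position. We produce the free position from a semicircular family that has a hidden tensor structure, and record that structure in a perturbation of small rank and small amplitude. The joint distribution then forces all microstates to be very special (\S4). A very short liberation time, on the other hand, makes the record useless to the liberation gradient (\S3). The estimate behind the latter fact, Lemma \ref{L-cum}, is an operator-valued form of the cumulant bound in \cite[\S3]{OAI}, and a classical analogue is due to Schramm and Wein \cite{SW}. A tensor structure invisible in the distribution of a semicircular family also underlies \cite{OAI},\cite{J}. Counting microstates by nets goes back to Voiculescu \cite{V3}, and our proof of $i^*\le-\orb$ follows \cite{JP}.

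We work in a tracial $W^*$-probability space $(\mathcal M,\tau)$, enlarged whenever needed, and write $\E_B$ for the conditional expectation onto $B$. A \emph{position} $\pi$ of $A_1,\dots,A_n$ is a tuple of trace-preserving unital embeddings into $\mathcal M$. Its liberation $\pi(t)$ is obtained by conjugating $A_i$ by $U_i(t)$, where the $U_i$ are free unitary Brownian motions \cite{B}, free from each other and from everything else. On the algebraic free product of the $A_i$ let $\delta_i$ be the derivation with $\delta_ia=a\otimes1-1\otimes a$ on $A_i$ and $\delta_i=0$ on the other algebras. The liberation gradient $j_i\in L^2(\bigvee_lA_l)$ is defined by $\tau(j_iF)=(\tau\otimes\tau)(\delta_iF)$ for all $F$. Since $\sum_i\delta_iF=F\otimes1-1\otimes F$, we have $\sum_ij_i=0$. Following \cite[Remarks 10.2 (c)]{V6} we put
\[
\varphi^*(\pi)=\sum_i\|j_i\|_2^2,\qquad i^*(\pi)=\frac12\int_0^\infty\varphi^*(\pi(t))\,dt,
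\]
with $\varphi^*=+\infty$ if some $j_i$ does not exist. If $\mathbf X_i$ is a finite self-adjoint generating tuple of $A_i$, then
\[
\orb(\pi)=\sup_R\inf_{m,\delta}\limsup_{N\to\infty}\frac1{N^2}\log\sup_{\mathbf A}\mathrm{Haar}\big\{(V_i)\in\mathrm U(N)^n:(V_i\mathbf A_iV_i^*)_i\in\Gamma_R(\mathbf X;N,m,\delta)\big\},
\]
where $\Gamma_R$ is Voiculescu's microstate space. We use the following facts from \cite{HMU},\cite{U14}. The value does not depend on the generators. It does not decrease when the $A_i$ are replaced by subalgebras or some of them are omitted. For finite-dimensional $A_i$, the supremum over $\mathbf A$ may be replaced by any fixed sequence of matrix approximants of the $\mathbf X_i$. For operator-valued cumulants $\kappa^D$ we refer to \cite{Sp}, and for free compressions and free projections to \cite{NS}.

\section{Free Cumulants and Free Unitary Brownian Motion}

\begin{lemma}\label{L-cum}
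Let $D\subset\mathcal M$ be a finite-dimensional unital $*$-subalgebra with an orthonormal basis $\mathcal D$. Let $Z_\alpha=Y_\alpha+\sigma_\alpha S_\alpha$, $1\le\alpha\le p$, where $Y_\alpha=Y_\alpha^*$, $\sigma_\alpha>0$, and $(S_\alpha)$ is a standard semicircular family free from $W^*(D,Y)$. Then for every $a\in\mathcal M$
\[
\|\E_{W^*(D,Z)}(a)\|_2^2\le\sum_{r\ge0}\ \sum_{\alpha_1,\dots,\alpha_r}\ \sum_{d_0,\dots,d_r\in\mathcal D}\frac{|\tau(\kappa^D_{r+1}(ad_0,Z_{\alpha_1}d_1,\dots,Z_{\alpha_r}d_r))|^2}{\sigma_{\alpha_1}^2\cdots\sigma_{\alpha_r}^2}.
\]
\end{lemma}
\begin{proof}
For a word $w=(d_0,\alpha_1,d_1,\dots,\alpha_r,d_r)$ let $\mathsf k^Z_a(w)$ be the trace of the above cumulant, and put $\sigma_w=\sigma_{\alpha_1}\cdots\sigma_{\alpha_r}$. By continuity $\mathsf k_a^Z$ makes sense for $a\in L^2$. Sorting the moment--cumulant formula by the block containing $a$ gives
\begin{equation}\label{E-block}
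\tau(a\,d_0Z_{\alpha_1}d_1\cdots Z_{\alpha_r}d_r)=\sum_{V\subset\{1,\dots,r\}}\mathsf k^Z_a(w_V),
\end{equation}
where $w_V$ keeps the letters in $V$ and replaces each gap by its $\E_D$-expectation. Hence $\mathsf k_a^Z$ determines $\E_{W^*(D,Z)}(a)$.

Identify $L^2(W^*(D,S))$ with $\bigoplus_rL^2(D)\otimes(\C^p\otimes L^2(D))^{\otimes r}$, and let $W(w)$ be the elementary tensor corresponding to $w$. These vectors are orthonormal when the $d_i$ run over $\mathcal D$. Writing $S_\alpha$ as a creation plus an annihilation operator, we get $d_0S_{\alpha_1}d_1\cdots S_{\alpha_r}d_r=\sum_VW(w_V)$, the gaps now being computed for $S$. Comparison with \eqref{E-block} and induction on $r$ show that $\mathsf k^S_\zeta(w)=\tau(\zeta W(w))$ for $\zeta\in L^2(W^*(D,S))$. By freeness over $D$ we have $\mathsf k^Z_\zeta(w)=\sigma_w\mathsf k^S_\zeta(w)$. If the series in the statement converges, put $\zeta=\sum_w\sigma_w^{-1}\mathsf k^Z_a(w)W(w)^*$. Then $\mathsf k^Z_\zeta=\mathsf k^Z_a$, so $\zeta$ and $a$ have the same conditional expectation, and $\|\zeta\|_2^2$ is the sum of the series.
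\end{proof}

For a probability measure $\mu$ on $\mathbb T$ put $\eta_\mu(\zeta)=1-\big(\int(1-\zeta u)^{-1}\mu(du)\big)^{-1}$. The functions $\eta_\mu$ are exactly the analytic self-maps of the unit disk $\mathbb D$ fixing $0$. For measures with non-zero mean, $\eta_\mu^{-1}(w)/w$ is multiplicative under $\boxtimes$ near $w=0$. The distribution $\nu_t$ of a free unitary Brownian motion $U_t$ satisfies \cite{B}
\begin{equation}\label{E-eta}
\eta_{\nu_t}^{-1}(w)=w\exp\Big(\frac t2\,\frac{1+w}{1-w}\Big).
\end{equation}
Let $\partial'$ be the derivation with $\partial'U_t=1\otimes U_t$ and $\partial'U_t^*=-U_t^*\otimes1$ that kills a given algebra free from $U_t$. By \cite[\S8]{V6}, if $\nu_t$ has a density with bounded conjugate function, then there is $\xi_t\in W^*(U_t)$ with $\tau(\xi_tF)=(\tau\otimes\tau)(\partial'F)$ for all polynomials $F$. It is that conjugate function up to a factor of modulus one, densities being taken with respect to the Haar probability measure. Put $\mathsf F(t)=\|\xi_t\|_2^2$.

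\begin{lemma}\label{L-F}
The measure $\nu_t$ has a density bounded by $1+2/\sqrt t$. Moreover $\mathsf F(t)\le4/t$ for $t>0$, and $\mathsf F(t)\le9e^{-t/2}$ for $t\ge16$.
\end{lemma}
\begin{proof}
Write $\eta=\eta_{\nu_t}$, and let $H=(1+\eta)/(1-\eta)$ be the Herglotz transform of $\nu_t$. By \eqref{E-eta}, $\eta(\zeta)e^{tH(\zeta)/2}=\zeta$ on $\mathbb D$. Hence
\[
1+\frac{4\,\mathrm{Re}H}{|H-1|^2}=|\eta|^{-2}>e^{t\,\mathrm{Re}H}>1+t\,\mathrm{Re}H,
\]
so that $|H-1|<2/\sqrt t$. If $t\ge16$, then $\mathrm{Re}H\ge1/2$, whence $|\eta|\le e^{-t/4}$ and $|H-1|\le3e^{-t/4}$. The boundary values of $\mathrm{Re}H$ and $\mathrm{Im}H$ are the density and its conjugate function.
\end{proof}

The next lemma is a multiplicative counterpart of the decomposability of the semicircle law found by Bercovici and Voiculescu \cite{BV}.

\begin{lemma}\label{L-dec}
There is $c_*>0$ with the following property. If $0<t\le1$ and $\rho$ is a probability measure supported in $\{u\in\mathbb T:|u-1|\le c_*\sqrt t\}$, then $\nu_t=\nu'\boxtimes\rho$ for some probability measure $\nu'$ on $\mathbb T$.
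\end{lemma}
\begin{proof}
Put $r=\sqrt t/4$ and $\Omega=\{w\in\mathbb D:|1-w|>r\}$. For $|\zeta|\le2$ and $|1-\zeta|\ge r/4$ we have
\[
\int\frac{\rho(du)}{1-\zeta u}=\frac{1+O(c_*r/|1-\zeta|)}{1-\zeta},
\]
so $|\eta_\rho(\zeta)-\zeta|<r/8$ there if $c_*$ is small. By Rouch\'e's theorem, for $w$ near $\overline\Omega$ the equation $\eta_\rho(\zeta)=w$ has a unique solution $g(w)$ within $r/4$ of $w$. The function $g$ is analytic and injective, and $g(0)=0$. The real part of the above integral is $>1/2$, $=1/2$ or $<1/2$ according as $|\zeta|<1$, $=1$ or $>1$. Hence $|g|\le1$ on $\overline\Omega$, with equality on $\overline\Omega\cap\mathbb T$.

The function $\Phi(w)=w^2g(w)^{-1}\exp\big(\frac t2\frac{1+w}{1-w}\big)$ is analytic near $\overline\Omega$, and its only zero there is a simple one at $0$. On $\partial\Omega\cap\mathbb T$ we have $|\Phi|=1$. On the rest of $\partial\Omega$ we have $|w|\ge3/4$ and $|\Phi(w)|\ge|w|^2\exp(8(1-|w|^2))\ge1$. By Rouch\'e's theorem again, $\Phi$ takes each value in $\mathbb D$ exactly once in $\Omega$. The inverse map $\mathbb D\to\Omega$ is $\eta_{\nu'}$ for some $\nu'$, and \eqref{E-eta} shows that $\nu'\boxtimes\rho=\nu_t$.
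\end{proof}

\section{A Model and Its Liberation Fisher Information}

In this section and the next we fix one of the following tuples, with arbitrary faithful traces.
\begin{itemize}
\item[(I)] $n=3$, and $A_1,A_2,A_3$ are generated by non-trivial projections $P,q,T$, respectively.
\item[(II)] $n=2$, $A_1$ is generated by a non-trivial projection $P$, and $A_2=\C^3$ has minimal projections $T$, $q-T$, $1-q$.
\item[(III)] $n=2$, $A_1$ is as in (II), and $A_2=M_2$ is generated by a partial isometry $b$ with $bb^*=q=1-b^*b$.
\end{itemize}
In any position we use the same letters for the images of these generators. We put $x=qPq$, and in case (III) also $T=bPb^*$.

The parameter $k$ runs over large powers of $4$, and $C,c$ denote positive constants independent of $k$. We put
\[
\varepsilon=k^{-a_1},\qquad K=k^{a_2},\qquad\lambda=k^{-a_3},\qquad t_0=k^{-a_4}.
\]
The positive integers $a_1,\dots,a_4$ are independent of $k$, and each is chosen sufficiently large in terms of the preceding ones. Every requirement on them below respects this order.

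\medskip
We first embed the $A_i$ in $D_0=M_m\otimes\mathcal Z$, where $m$ is a fixed large even integer and $\mathcal Z$ is finite-dimensional and abelian. The embeddings are block diagonal for $\C^m=\C^2\oplus\C^2\oplus\C^2\oplus\C^{m-6}$. On each of the three small blocks let $q=\mathrm{diag}(1,0)$, and in case (III) let $b=\left(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\right)$. On the $j$th block, $j=1,2$, let $P$ be a rank one projection with upper left entry $j/3$, and in cases (I), (II) let $T=\mathrm{diag}(1,0)$. On the third block let $P=T=0$. On $M_{m-6}\otimes\mathcal Z$ let the $A_i$ commute with each other, with traces chosen so that the whole embeddings preserve the trace. This is possible for large $m$ and a suitable $\mathcal Z$.

Put $D=M_k\otimes D_0=M_{km}\otimes\mathcal Z$, and regard $A_i$ as $1\otimes A_i$. Let $e$ be the unit of the first of the $k$ diagonal copies of $D_0$, and $z=1-e$. For $j=1,2$ let $e_j$ be the upper left matrix unit of the $j$th block in the first copy. Let $f$ be the upper left matrix unit of the third block in the second copy. Let $\iota_j\in M_{km}$ be the matrix unit with $\iota_j^*\iota_j=e_j$ and $\iota_j\iota_j^*=f$. Thus $\tau(e)=1/k$ and $\tau(f)=1/(km)$.

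Next put $L=K^{3/2}$ and $\gamma=K^{-1/16}$. There are self-adjoint unitaries $\mathsf p_1,\dots,\mathsf p_L\in M_K$ with
\begin{equation}\label{E-pauli}
\Big\|\frac1L\sum_l\mathsf p_ly\mathsf p_l-\tr(y)1\Big\|\le\gamma^2\|y\|,\qquad y\in M_K
\end{equation}
(cf.\ \cite{AS}). Indeed, choose them independently and uniformly among the $K^2$ tensor products of Pauli matrices. These products form an orthonormal basis of eigenvectors of the averaging map, and each non-trivial eigenvalue is a mean of $L$ independent signs. By Hoeffding's inequality, all non-trivial eigenvalues have modulus at most $K^{-5/8}$ with positive probability. Now use $\|y\|_2\le\|y\|\le K^{1/2}\|y\|_2$.

Let $g_{\alpha l}$, $1\le\alpha\le2(n-1)$, $1\le l\le L$, be a standard semicircular family free from $D$. Put
\[
\mathcal L=W^*(D,g),\qquad\widetilde{\mathcal M}=M_K\otimes\mathcal L,\qquad\mathcal N=M_K\otimes D,\qquad h_\alpha=L^{-1/2}\sum_l\mathsf p_l\otimes g_{\alpha l}.
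\]
The family $(h_\alpha,g_{\alpha l})$ is $\mathcal N$-valued semicircular, and all its covariance maps are contractions. The covariance of $h_\alpha$ and $h_\beta$ is $\delta_{\alpha\beta}\Theta$, where $\Theta(y\otimes d)=\tau(d)L^{-1}\sum_l\mathsf p_ly\mathsf p_l$. By \eqref{E-pauli},
\begin{equation}\label{E-theta}
\|\Theta-\tau(\cdot)1\|_{\mathcal N\to\mathcal N}\le\gamma^2.
\end{equation}
Since $\Theta=\tau$ on $D$, the $h_\alpha$ form a standard semicircular family free from $D$. So do
\[
X_\alpha=\sqrt{1-\varepsilon^2}\,h_\alpha+\varepsilon S_\alpha,
\]
where $(S_\alpha)$ is a standard semicircular family free from $\widetilde{\mathcal M}$. For $i<n$ put $\mathsf c_i=(X_{2i-1}+\sqrt{-1}X_{2i})/\sqrt2$, and let $u_i$ be $e$ plus the polar part of $z\mathsf c_iz$. In $z\mathcal Mz$ the $u_iz$ are Haar unitaries, free from each other and from $zDz$. Consider the position
\[
\pi^\flat=(u_1A_1u_1^*,\dots,u_{n-1}A_{n-1}u_{n-1}^*,A_n).
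\]
It commutes with $z$. It is the free position on $z$, and the above position in $D_0$ on $e$.

Finally we record the hidden structure in $f\widetilde{\mathcal M}f=M_K\otimes f\mathcal Lf$. Identify $\mathcal L$ with $M_{km}(f\mathcal Lf)$. List the matrix entries of all the $g_{\alpha l}$, together with the minimal projections of $f\mathcal Z$. The list has at most $4L(km)^2+\dim\mathcal Z\le K^2/8$ members. Let $B\in M_K(f\mathcal Lf)$ be strictly upper triangular, with $B_{1s}=f$ for $s\ge2$, with the members of the list in distinct further places, and with zeros elsewhere. Then $\|B\|\le2K$. With the matrix units $E_{rs}$ of $M_K$ put
\[
y_1=\sum_{s=1}^K\frac{K+s}{2K}E_{ss}\otimes f,\qquad y_2=\frac34f+\frac{B+B^*}{16K},
\]
so that $f/2\le y_j\le f$, and put
\[
Y=y_1\iota_1+y_2\iota_2,\qquad v=\exp(\lambda(Y-Y^*)).
\]
Let $\pi$ be the position obtained from $\pi^\flat$ by replacing $A_n$ with $vA_nv^*$. In cases (II), (III) the unitary $v$ is the identity on $1-q$. Hence, in all three cases, passing from $\pi^\flat$ to $\pi$ replaces $(x,T)$ by $(x,vTv^*)$. Our example is $\pi(t_0)$.

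\medskip
Put $t_1=\varepsilon^2/k$ and $\sigma=c_*\sqrt{t_1}/6$. Let $O=v+\sigma(S_1'+\sqrt{-1}S_2')$, where $S_1',S_2'$ are free standard semicirculars, free from $W^*(\widetilde{\mathcal M},S)$. We require $\gamma\le\varepsilon k^{-2}$ and $\lambda K^2\le\sigma k^{-2}$. The next lemma says that knowing $O$ hardly changes the conjugate variables of $X$.

\begin{lemma}\label{L-hide}
For large $k$ and every $\alpha$ we have $\|\E_{W^*(D,X,O)}(\varepsilon^{-1}S_\alpha)-X_\alpha\|_2\le1/k$.
\end{lemma}
\begin{proof}
For a polynomial $y$ in the $g$'s over $\mathcal N$, let $\|y\|_*$ be the infimum of $\sum(2/\gamma)^r\|n_0\|\cdots\|n_r\|$ over all representations of $y$ as a sum of monomials $n_0gn_1\cdots gn_r$. This norm is submultiplicative, and $\|Y\|_*\le K^2$. Hence the real and imaginary parts of $v-1$ are operator norm limits of polynomials with $\|\cdot\|_*\le4\lambda K^2$.

Consider a $D$-valued cumulant with $i$ arguments of the form $h_\beta d$ and $j\ge1$ arguments of the form $yd$, in any order, where the $d$'s are in $D$ and the $y$'s are polynomials. We claim that its norm is at most
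\begin{equation}\label{E-kappa}
16^{i+j}(2\gamma)^i\prod\|y\|_*\prod\|d\|.
\end{equation}
Replace each $h_\beta$ by $h_\beta+\sqrt s\,S_\beta$, $s\ge0$. As $j\ge1$, the cumulant does not change, by freeness over $D$. The new family is again $\mathcal N$-valued semicircular together with the $g$'s, with $\Theta$ replaced by $\Theta+s\tau(\cdot)1$. Expand the cumulant by M\"obius inversion, the $y$'s into monomials, and the moments into non-crossing pairings. The result is a polynomial in $s$ that is constant for $s\ge0$, so we may evaluate it at $s=-1$. There are at most $4^{i+j}$ non-crossing partitions, with M\"obius coefficients bounded by $4^{i+j}$. If the chosen monomials contain $r$ letters $g$ in total, then there are at most $2^{i+r}$ pairings, and each has at least $(i-r)/2$ pairs joining two $h$'s. At $s=-1$ such a pair contributes a map of norm at most $\gamma^2$, by \eqref{E-theta}. All the other maps involved, including $\E_D$, are contractions. This proves \eqref{E-kappa}.

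Apply Lemma \ref{L-cum} to $a=\varepsilon^{-1}S_\alpha-X_\alpha$ and the family consisting of the $X_\beta$, $\mathrm{Re}(O-1)$ and $\mathrm{Im}(O-1)$. Words with no letter from $O$ contribute nothing, because $X$ is a standard semicircular family free from $D$. For the other words, freeness leaves only the cumulant of $-\sqrt{1-\varepsilon^2}\,h_\alpha$ with the $\sqrt{1-\varepsilon^2}\,h_\beta$ and the two parts of $v-1$. Normalized matrix units give an orthonormal basis of $D$ with $\sum_d\|d\|^2\le Ck^3$. By \eqref{E-kappa} the series in Lemma \ref{L-cum} is therefore at most
\[
Ck^3\gamma^2\sum_{i\ge0,\,j\ge1}\Big(\frac{Ck^3\gamma^2}{\varepsilon^2}\Big)^i\Big(\frac{Ck^3\lambda^2K^4}{\sigma^2}\Big)^j\le k^{-2}.\qedhere
\]
\end{proof}

\begin{proposition}\label{P-small}
We have $i^*(\pi(t_0))\le Ck^{-1}\log k$.
\end{proposition}
\begin{proof}
Fix $t>0$ and $i<n$. Put $w_l=U_l(t)u_l$ for $l<n$, and $w_n=U_n(t)v$. On the $*$-polynomials in the $w_l$ over $D$ consider the derivations with
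\[
\partial w_i=w_i\otimes1,\qquad\partial'w_i=1\otimes w_i,\qquad\partial^zw_i=w_iz\otimes z,
\]
which respect $w_i^*w_i=1$ and kill $D$ and the other $w_l$. Checking on words, we find
\[
(\tau\otimes\tau)(\partial G)=(\tau\otimes\tau)(\partial'(w_iGw_i^*)),\qquad(\tau\otimes\tau)(\partial^zG)=(\tau\otimes\tau)(\partial(zGz)).
\]
Let $\xi_t$ be the element of \S2 for $U_i(t)$, and put $\xi=\E_{W^*(D,w)}(u_i^*\xi_tu_i)$. The first identity gives $\tau(\xi G)=(\tau\otimes\tau)(\partial G)$. Since $\delta_i=-\partial'$ on the algebra generated by the $w_lA_lw_l^*$, the gradient $j_i$ of $\pi(t)$ is a conditional expectation of $-w_i\xi w_i^*$. As $e$ commutes with $u_i$ and is free from $U_i(t)$, we obtain
\begin{equation}\label{E-j}
\|j_i\|_2\le\|\xi\|_2\le\mathsf F(t)^{1/2},\qquad\|\xi-z\xi z\|_2\le2(\mathsf F(t)/k)^{1/2}.
\end{equation}

We estimate $z\xi z$ by moving $\mathsf c=\mathsf c_i$ instead of $U_i(t)$. Let $\mathcal Q_0$ be a von Neumann algebra containing $D$, $w_n$, the $U_l(t)$ with $l<n$ and the $\mathsf c_l$ with $l\ne i$, such that $S_{2i-1},S_{2i}$ are free from $W^*(\mathcal Q_0,h)$. Put $\mathcal Q=W^*(\mathcal Q_0,\mathsf c)$. The conjugate variables of $X_{2i-1},X_{2i}$ relative to $\mathcal Q_0$ are the $\E_{\mathcal Q}(\varepsilon^{-1}S_\alpha)$. Hence
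\[
\zeta=\E_{\mathcal Q}(S_{2i-1}-\sqrt{-1}S_{2i})/(\sqrt2\,\varepsilon)
\]
and $\zeta^*$ are conjugate to the difference quotients in $\mathsf c$ and $\mathsf c^*$, respectively. Define $\partial^z\mathsf c=\mathsf cz\otimes z$, $\partial^z\mathsf c^*=-z\otimes z\mathsf c^*$ and $\partial^z\mathcal Q_0=0$. Test $\zeta$ against $\mathsf czGz$, test $\zeta^*$ against $zGz\mathsf c^*$, and subtract. This gives
\begin{equation}\label{E-rot}
(\tau\otimes\tau)(\partial^zG)=\tau\big(z(\zeta\mathsf c-\mathsf c^*\zeta^*)z\,G\big),\qquad G\in\mathcal Q_0\langle\mathsf c,\mathsf c^*\rangle.
\end{equation}
With $\hat{\mathsf c}=z\mathsf cz$ we have $\partial^z(\hat{\mathsf c}\hat{\mathsf c}^*)=0$. So, for a real polynomial $\psi$, the element $u=e+\psi(\hat{\mathsf c}\hat{\mathsf c}^*)\hat{\mathsf c}$ satisfies $\partial^zu=uz\otimes z$ and $\partial^zu^*=-z\otimes zu^*$. Such elements approximate $u_i$ boundedly and $*$-strongly. Thus \eqref{E-rot} also holds for polynomials in the $w_l$ over $D$, with the earlier meaning of $\partial^z$. It follows that $z\xi z=\E_{W^*(D,w)}(z(\zeta\mathsf c-\mathsf c^*\zeta^*)z)$, and therefore
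\begin{equation}\label{E-zxz}
\|z\xi z\|_2\le4\|\zeta-\mathsf c^*\|_2.
\end{equation}
This is always at most $C/\varepsilon$.

Now let $t\ge t_1$. We have $O=(1+\sigma(S_1'+\sqrt{-1}S_2')v^*)v$, and $(S_1'+\sqrt{-1}S_2')v^*$ is a circular element of norm at most $3$, free from $W^*(\widetilde{\mathcal M},S)$. So the polar part of $O$ is $U'v$, where $U'$ is a unitary free from $W^*(\widetilde{\mathcal M},S)$ with $\|U'-1\|\le6\sigma=c_*\sqrt{t_1}$. By Lemma \ref{L-dec} and $\nu_t=\nu_{t-t_1}\boxtimes\nu_{t_1}$, there is a unitary $V$, free from everything else, such that $VU'$ has distribution $\nu_t$. We may thus take $U_n(t)=VU'$, so that $w_n\in W^*(V,O)$, and
\[
\mathcal Q=W^*(D,X,O,V,U_1(t),\dots,U_{n-1}(t)).
\]
The last $n$ unitaries are free from $W^*(\widetilde{\mathcal M},S,S')$, so they do not affect $\E_{\mathcal Q}(S_\alpha)$. Lemma \ref{L-hide} and \eqref{E-zxz} now give $\|z\xi z\|_2\le C/k$.

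Together with \eqref{E-j} and $j_n=-\sum_{i<n}j_i$, this shows that
\[
\varphi^*(\pi(t))\le C\min\big\{\mathsf F(t),\ k^{-1}\mathsf F(t)+\varepsilon^{-2}1_{\{t<t_1\}}+k^{-2}\big\}.
\]
Use the second bound on $[t_0,k]$ and the first on $[k,\infty)$. By Lemma \ref{L-F},
\[
i^*(\pi(t_0))=\frac12\int_{t_0}^\infty\varphi^*(\pi(t))\,dt\le C\big(k^{-1}\log(1/t_0)+t_1\varepsilon^{-2}+k^{-1}+e^{-k/2}\big).\qedhere
\]
\end{proof}

\section{Analysis of Orbital Microstates of the Model}

We will show that a fixed portion of $T$ is almost a Lipschitz function of $x$ and two operators of small rank. By a \emph{term of size $\Lambda$} we mean an element $\mathcal F$ of the universal unital $C^*$-algebra of finitely many self-adjoint contractions such that $\|\mathcal F\|\le\Lambda$ and
\[
\|\mathcal F(\mathbf a)-\mathcal F(\mathbf a')\|_2\le\Lambda\max_i\|a_i-a_i'\|_2
\]
for all tuples of self-adjoint contractions in any tracial $W^*$-probability space. Other bounded variables are handled by rescaling and taking real and imaginary parts.

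A Lipschitz function on $\mathbb R$ acts on self-adjoint operators with the same Lipschitz constant for $\|\cdot\|_2$. Hence terms are closed under sums, products, adjoints and Lipschitz functional calculus. They are also closed under substitution, after the inner terms are truncated to $[-1,1]$. Likewise, the entries of a term evaluated at matrices of terms are terms. Each of these operations produces a size polynomial in the sizes, Lipschitz constants, numbers of summands and matrix dimensions involved. Since terms are norm limits of polynomials, a strict inequality between traces of terms that holds in a position also holds for all sufficiently good microstates consisting of contractions.

In the free position the distributions of $x$ and $T$ have continuous densities on $(0,1)$, by the known law of two free projections. The density for $x$ is not identically zero. Fix a non-degenerate closed interval $J\subset(0,1)\setminus\{1/3,2/3\}$ on which it is positive. In $\pi^\flat$ the spectrum of $xe$ lies in $\{0,1/3,2/3,1\}$, so $1_J(x)\le z$.

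\begin{lemma}\label{L-F1}
There is a term $\mathcal F$ of size $\Lambda=K^{C_0}$, with $C_0$ an absolute constant, such that in the position $\pi^\flat$
\[
\big\|1_J(x)\big(T-\mathcal F(x,y_1^2,y_2^2)\big)1_J(x)\big\|_2\le Ck^{-1/2}.
\]
\end{lemma}
\begin{proof}
Divide $J$ into $k^2$ equal intervals, and let $p_r$ be the corresponding spectral projections of $x$. Work in the corner $z$ in case (I), and in the corner $zq$ in cases (II), (III). There $f$ is free from $x$. The normalized trace $\beta$ of $f$ is of order $1/k$, and the normalized trace $\alpha$ of $p_r$ is at most $Ck^{-2}$. The spectrum of $p_rfp_r$ in $p_r\mathcal Mp_r$ lies between the two numbers $(\sqrt{\beta(1-\alpha)}\pm\sqrt{\alpha(1-\beta)})^2$. Hence $\Pi=\beta^{-1}\sum_rp_rfp_r$ satisfies $\|\Pi-1_J(x)\|\le Ck^{-1/2}$. Moreover
\[
\Pi T\Pi=\beta^{-2}\sum_{r,s}p_rG_{rs}p_s,\qquad G_{rs}=fp_rTp_sf.
\]
It therefore suffices to approximate $p_r$ by a contractive term in $x$, and $G_{rs}$ by a term in $y_1^2,y_2^2$, both to within $Ck^{-7}$ in $\|\cdot\|_2$.

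Since the density is bounded near $J$, we have $\|p_r-\phi_r(x)\|_2\le Ck^{-7}$ for some $\phi_r:\mathbb R\to[0,1]$ with Lipschitz constant $k^{14}$. With $\hat{\mathsf c}_i=z\mathsf c_iz$ and $0<\varrho<1$, the quarter circle law gives
\[
\big\|u_i-e-\max(\hat{\mathsf c}_i\hat{\mathsf c}_i^*,\varrho^2)^{-1/2}\hat{\mathsf c}_i\big\|_2\le C\sqrt\varrho,
\]
and the approximant of $u_i$ is a contraction given by a term of size $C\varrho^{-3}$. Take $\varrho=k^{-42}$. Let $\mathbf d$ consist of $e$ and the generators of the $A_i\subset D$. We obtain terms $\mathcal G_{rs}$ of size $Ck^{140}$ with $\|G_{rs}-f\mathcal G_{rs}(X,\mathbf d)f\|_2\le Ck^{-7}$. Since $\|X_\alpha-h_\alpha\|_2\le2\varepsilon$, the same estimate holds with $h$ in place of $X$, provided $a_1\ge147$.

It remains to see that $f\mathcal G_{rs}(h,\mathbf d)f$ is the value at $(y_1^2,y_2^2)$ of a term whose size is a fixed power of $K$. The elements $f$ and $y_2$ are Lipschitz functions of $y_2^2$, and the $E_{ss}\otimes f$ are functions of $y_1^2$ with Lipschitz constants $O(K)$. Compressing $y_2$ by the latter gives all $E_{rs}\otimes B_{rs}$. The first row of $B$ yields all matrix units $E_{rs}\otimes f$, and then we obtain $E_{rs}\otimes y$ for all $r,s$ and every member $y$ of the list in \S3. Under $\widetilde{\mathcal M}=M_{km}(f\widetilde{\mathcal M}f)$, the entries of $h$ and $\mathbf d$ are linear combinations of these elements, with polynomially many summands and bounded coefficients. Evaluate $\mathcal G_{rs}$ at these matrices of terms, take the diagonal entry corresponding to $f$, and multiply by $f$.
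\end{proof}

\begin{lemma}\label{L-F2}
There are terms $0\le\mathcal Y_1,\mathcal Y_2\le1$ in the generators of $A_1,\dots,A_n$ whose values in the position $\pi(t_0)$ satisfy $\|\mathcal Y_j-y_j^2\|_2\le C\lambda$.
\end{lemma}
\begin{proof}
In $\pi^\flat$ we have $e_j=1_{\{j/3\}}(x)$. Put $R_j=1_{\{1\}}(T)=T$ in cases (I), (II), and $R_j=1_{\{1-j/3\}}(T)=e_j$ in case (III). In all cases $R_je_j=e_j$ and $R_jf=0$. Since $Y^*e_j=0$, we get, in operator norm,
\[
(vR_jv^*-1)e_j=\lambda[Y-Y^*,R_j]e_j+O(\lambda^2)=\lambda y_j\iota_j+O(\lambda^2).
\]
Hence
\[
\lambda^{-2}(vR_jv^*-1)e_j(vR_jv^*-1)=y_j^2+O(\lambda).
\]
Now $e_j$ and $vR_jv^*$ are eigenprojections of $x$ and $vTv^*$, which are the elements $x$ and $T$ of the position $\pi$. Near the eigenvalues in question, the rest of each distribution has a bounded density. So these projections are within $C\lambda^3$ in $\|\cdot\|_2$ of $[0,1]$-valued functions of $x$ and $vTv^*$ with Lipschitz constant $\lambda^{-6}$. Substitute these functions in the last display and truncate to $[0,1]$. This gives terms of size $C\lambda^{-8}$ with the desired property in $\pi$. Since $\|U_i(t_0)-1\|_2\le\sqrt{t_0}$, the property persists in $\pi(t_0)$ if $t_0\le\lambda^{18}$.
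\end{proof}

\begin{proposition}\label{P-large}
For large $k$ we have $\orb(\pi(t_0))\le-c\log k$.
\end{proposition}
\begin{proof}
We require $\lambda\le\Lambda^{-1}k^{-3}$. Fix a smaller non-degenerate interval $J'$ and Lipschitz functions $\omega,\omega'$ with $0\le\omega'\le1_{J'}\le\omega\le1_J$ and $\omega'\ne0$. For large $k$ the following inequalities hold in $\pi(t_0)$, with $c_0>0$ independent of $k$:
\begin{gather}
\big\|\omega(x)\big(T-\mathcal F(x,\mathcal Y_1,\mathcal Y_2)\big)\omega(x)\big\|_2<Ck^{-1/2},\label{E-a}\\
\tau\big(\min(1,\Lambda k\,\mathcal Y_j)\big)<1/k\qquad(j=1,2),\label{E-b}\\
\min_{0\le s\le1}\|\omega'(x)(T-s)\omega'(x)\|_2>c_0.\label{E-c}
\end{gather}
The first two follow from Lemmas \ref{L-F1} and \ref{L-F2} and $\tau(f)=1/(km)$, because the generators in $\pi(t_0)$ and in $\pi^\flat$ differ by $O(\lambda)$ in $\|\cdot\|_2$. For the third, note that $\pi(t_0)$ converges in distribution to the free position as $k\to\infty$. In the free position $T$ is non-scalar and free from $x$, in the whole algebra in case (I) and in the corner $q$ in the other cases. (In case (III), $x$ and $T$ are the diagonal entries of an element free from $M_2$; see \cite[Lecture 14]{NS}.) So the minimum in \eqref{E-c} has a positive limit.

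Choose $N\times N$ approximants in which the given projections are projections, with $T\le q$ in case (II) and $b$ a partial isometry satisfying $b=qb(1-q)$ in case (III). Conjugate them by independent Haar unitaries. We bound the probability that \eqref{E-a}--\eqref{E-c} hold, with $k$ fixed and $N\to\infty$. Put $Q=1_{J'}(x)\le q$.

By \eqref{E-b}, $\mathcal Y_j$ is within $(\Lambda k)^{-1}$ in operator norm of a positive contraction of rank at most $N/k$. Such a contraction is $MM^*$ for an $N\times\lfloor N/k\rfloor$ contraction $M$. The set of these $M$ has a $(\Lambda k)^{-1}$-net with at most $(3\Lambda k)^{2N^2/k}$ elements. So there is a deterministic set $\mathcal S$ of pairs of positive contractions, with $|\mathcal S|\le(3\Lambda k)^{4N^2/k}$, such that \eqref{E-a} and \eqref{E-b} imply
\begin{equation}\label{E-ball}
\|QTQ-Q\mathcal F(x,\mathbf y)Q\|_2\le\theta:=Ck^{-1/2}\quad\text{for some }\mathbf y\in\mathcal S.
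\end{equation}

Let $s_1\le\dots\le s_{N'}$ be the eigenvalues of $T'=QTQ$ on $Q\C^N$, and put $r=\lfloor c_0^2N/4\rfloor$. By \eqref{E-c} we have $\|Q(T-s)Q\|_2\ge c_0$ for all $s\in[0,1]$. Hence $N'\ge4r$, and the choice $s=s_r$ gives $c_0^2\le2r/N+(s_{N'-r+1}-s_r)^2$. Thus
\begin{equation}\label{E-gap}
s_{N'-r+1}-s_r\ge c_0/2.
\end{equation}

Conditionally on $P$ and $q$, the law of the matrices is unchanged if we conjugate those of $A_n$ by $W\oplus1$, where $W$ is a Haar unitary on $Q\C^N$. This operation fixes $x$, replaces $T'$ by $WT'W^*$, and preserves \eqref{E-gap}. Fix $\mathbf y$, and fix $T'$ satisfying \eqref{E-gap}. If both $W_0$ and $W$ bring $T'$ into the ball in \eqref{E-ball}, then $W'=W_0^*W$ satisfies $\|[W',T']\|_2\le2\theta$. The $r\times r$ block of $W'$ between the lowest and the highest $r$ eigenvectors of $T'$ then has Hilbert--Schmidt norm at most $4\theta\sqrt N/c_0$.

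Any $r$ columns of a Haar unitary are distributed as $\mathsf G(\mathsf G^*\mathsf G)^{-1/2}$, where $\mathsf G$ is a standard complex Gaussian $N'\times r$ matrix. This isometry is independent of $\mathsf G^*\mathsf G$, and $\|\mathsf G\|\le3\sqrt N$ with probability at least $1/2$. So the probability of the above event is at most twice the probability that an $r\times r$ Gaussian matrix has Hilbert--Schmidt norm at most $12\theta N/c_0$. By the volume of a ball in $\C^{r^2}$, it is at most $2(C\theta)^{2r^2}$. Summing over $\mathcal S$, we obtain
\[
\orb(\pi(t_0))\le\frac4k\log(3\Lambda k)+\frac{c_0^4}8\log(Ck^{-1/2}).
\]
Since $\Lambda$ is a fixed power of $k$, the assertion follows.
\end{proof}

\section{Free Mutual Information versus Orbital Free Entropy}

We begin with the general inequality. The argument is that of Jekel and Pi \cite{JP}, carried out on the unitary group.

\begin{proposition}\label{P-ineq}
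Every position $\pi$ of finitely generated algebras satisfies $i^*(\pi)\le-\orb(\pi)$.
\end{proposition}
\begin{proof}
Fix a cut-off $R$, and suppose that the corresponding value $\chi_R$ in the definition of $\orb(\pi)$ is finite. Along a sequence $N\to\infty$ choose matrix tuples $\mathbf A_i$ and sets $\Gamma\subset\mathrm U(N)^n$ of increasingly accurate orbital microstates with $\liminf N^{-2}\log\mathrm{Haar}(\Gamma)\ge\chi_R$. Let $(H_a)$ be a basis of the Hermitian matrices, orthonormal for $N\Tr$. Let $\nabla_{ia}$ be the derivative along $V_i\mapsto e^{\sqrt{-1}sH_a}V_i$. Let $\rho_t$ be the evolution of the normalized indicator of $\Gamma$ under $\frac12\sum_{i,a}\nabla_{ia}^2$, and put $\Xi_i=\sum_a(\nabla_{ia}\log\rho_t)H_a$. Write $\langle\cdot\rangle_t$ for the expectation under $\rho_t$. The entropy $\int\rho_t\log\rho_t$ is non-negative and non-increasing, and its derivative is $-\frac12N^2\sum_i\langle\tr\,\Xi_i^2\rangle_t$ for $t>0$. Hence
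\begin{equation}\label{E-dB}
-N^{-2}\log\mathrm{Haar}(\Gamma)\ge\frac12\int_0^\infty\sum_i\langle\tr\,\Xi_i^2\rangle_t\,dt.
\end{equation}
Let $F$ be a polynomial in the $V_l\mathbf A_lV_l^*$. Integration by parts and $\sum_aH_aMH_a=\tr(M)1$ give
\[
\langle\tr(\Xi_iF)\rangle_t=\sqrt{-1}\,\langle(\tr\otimes\tr)(\delta_iF)\rangle_t.
\]
Under $\rho_t$ the matrices are microstates conjugated by independent unitary Brownian motions. By \cite{B} and asymptotic freeness \cite{V98}, their joint distribution converges in probability to that of $\pi(t)$. The Cauchy--Schwarz inequality now gives, in $\pi(t)$,
\[
|(\tau\otimes\tau)(\delta_iF)|^2\le\|F\|_2^2\,\liminf_N\langle\tr\,\Xi_i^2\rangle_t
\]
whenever the lower limit is finite. In that case $j_i$ exists, by Riesz's and Kaplansky's theorems, and $\|j_i\|_2^2$ is at most the lower limit. Fatou's lemma and \eqref{E-dB} yield $-\chi_R\ge i^*(\pi)$.
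\end{proof}

The next lemma passes from the three minimal cases to arbitrary algebras.

\begin{lemma}\label{L-ext}
Let $A_1,\dots,A_n$ be finitely generated and $R^\omega$-embeddable, and let $A_i^0\subset A_i$ be finite-dimensional unital subalgebras. Let $\pi^0$ be a position of the $A_i^0$ generating an $R^\omega$-embeddable algebra. Then $\pi^0$ extends to a position $\pi$ of the $A_i$ such that, for $0<t\le1/2$,
\[
i^*(\pi(t))=i^*(\pi^0(t)),\qquad-Cn\log(1/t)\le\orb(\pi(t))\le\orb(\pi^0(t)).
\]
\end{lemma}
\begin{proof}
Let $\mathcal M_0$ be generated by $\pi^0$, put $\mathcal M_l=\mathcal M_{l-1}*_{A_l^0}A_l$, and let $\pi$ be the resulting position in $\mathcal M_n$. Free products of $R^\omega$-embeddable algebras amalgamated over a hyperfinite algebra are $R^\omega$-embeddable \cite{BDJ}, so $\mathcal M_n$ is.

Fix $t>0$ and write $A_l(t)$, $A_l^0(t)$ for the liberated algebras. Then $A_l(t)$ is free over $A_l^0(t)$ from $W^*(\mathcal M_{l-1},U_1(t),\dots,U_n(t))$. The latter contains the algebra $\mathcal B$ generated by the $A_i(t)$ with $i<l$ and the $A_i^0(t)$ with $i\ge l$. We claim that enlarging $A_l^0(t)$ to $A_l(t)$ leaves all the liberation gradients unchanged. They exist for $t>0$, being conditional expectations of the $-\xi_t$.

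The enlarged algebra is spanned by $\mathcal B$ and the words $w=b_0a_1b_1\cdots a_rb_r$ with $r\ge1$, $a_s\in A_l(t)$ and $b_s\in\mathcal B$, in which all letters except $b_0,b_r$ have zero expectation onto $A_l^0(t)$. Such a word has trace zero, even if $b_0\in L^2(\mathcal B)$. So $\tau(j_iw)=0$ for the old gradient $j_i$. If $i\ne l$, then each simple tensor in $\delta_iw$ has a factor that is again such a word, so $(\tau\otimes\tau)(\delta_iw)=0$ too. Thus $j_i$ is unchanged for $i\ne l$, and then so is $j_l=-\sum_{i\ne l}j_i$. This proves the claim, and hence the equality for $i^*$.

The upper bound for $\orb$ is monotonicity. The lower bound is Ueda's estimate \cite{U17}, whose proof in our case is as follows. The position $\pi$ has microstates in all large dimensions. The unitaries whose spectral distribution lies in a given neighborhood of $\nu_t$ form a conjugation invariant set. By the large deviation principle for Haar unitaries \cite{HP}, its measure is at least $\exp(N^2(\Sigma_t-o(1)))$, where $\Sigma_t=\iint\log|u-u'|\,\nu_t(du)\nu_t(du')$. By asymptotic freeness \cite{V98}, most $n$-tuples from this set turn the microstates of $\pi$ into microstates of $\pi(t)$. Hence $\orb(\pi(t))\ge n\Sigma_t$, and $\Sigma_t\ge-C\log(1/t)$ by the density bound in Lemma \ref{L-F}.
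\end{proof}

\begin{theorem}\label{T-main}
Let $n\ge2$, and let $A_1,\dots,A_n$ be finitely generated, $R^\omega$-embeddable tracial von Neumann algebras different from $\C$.
\begin{itemize}
\item[(1)] Every position satisfies $i^*\le-\orb$.
\item[(2)] {\rm(Izumi--Ueda, Hamdi)} If $n=2$ and $\dim A_1=\dim A_2=2$, then every position satisfies $i^*=-\orb$.
\item[(3)] In all other cases there are $c,C>0$ such that, for every large power $k$ of $4$, some position satisfies
\[
i^*\le C\,\frac{\log k}k,\qquad c\log k\le-\orb\le C\log k.
\]
\end{itemize}
\end{theorem}
\begin{proof}
Item (1) is Proposition \ref{P-ineq}, and item (2) is the main theorem of \cite{H2}, which extends \cite[Theorem 4.3]{IU}. We prove (3). If $n\ge3$, choose subalgebras $A_1^0,A_2^0,A_3^0$ as in case (I), and put $A_i^0=\C$ for $i>3$. If $n=2$, we may assume $\dim A_2\ge3$. Then $A_2$ either contains a unital copy of $\C^3$ or equals $M_2$, so we can choose subalgebras as in case (II) or (III).

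Let $\pi^0$ be the position called $\pi$ in \S3. It lies in $W^*(\widetilde{\mathcal M},S)$, which is built from finite-dimensional algebras and semicircular families by free products and a matrix amplification, and hence is $R^\omega$-embeddable. The algebras $A_i^0=\C$ have zero liberation gradient and do not affect $i^*$. Extend $\pi^0$ by Lemma \ref{L-ext} and liberate for time $t_0=k^{-a_4}$. Propositions \ref{P-small} and \ref{P-large} give the assertion.
\end{proof}

\begin{remarks}{\rm
(1) In the situation of Theorem \ref{T-main}\,(3), $-\orb$ is not bounded by any function of $i^*$ that is bounded near $0$, even among the positions where both are finite. In particular the two quantities are not proportional, which answers the question as formulated in \cite{U26}.

(2) If some $A_i$ is not $R^\omega$-embeddable, then the free position has $i^*=0$ and $\orb=-\infty$. So, among all tuples of at least two non-trivial finitely generated algebras, $i^*=-\orb$ holds in every position exactly for two projections.

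(3) The theorem classifies the algebras for which the identity always holds. It does not describe the individual positions in which it holds for the remaining algebras.
}\end{remarks}

\begin{thebibliography}{99}
\bibitem{AS} A.~Ambainis and A.~Smith, Small pseudo-random families of matrices: derandomizing approximate quantum encryption, in {\it Proc.\ RANDOM 2004}, Lecture Notes in Comput.\ Sci.\ 3122, 249--260.
\bibitem{BV} H.~Bercovici and D.~Voiculescu, Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables, {\it Probab.\ Theory Related Fields} 103 (1995), 215--222.
\bibitem{B} P.~Biane, Free Brownian motion, free stochastic calculus and random matrices, {\it Fields Inst.\ Commun.} 12 (1997), 1--19.
\bibitem{BCG} P.~Biane, M.~Capitaine and A.~Guionnet, Large deviation bounds for matrix Brownian motion, {\it Invent.\ Math.} 152 (2003), 433--459.
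\bibitem{BDJ} N.~Brown, K.~Dykema and K.~Jung, Free entropy dimension in amalgamated free products, {\it Proc.\ London Math.\ Soc.} 97 (2008), 339--367.
\bibitem{CK} B.~Collins and T.~Kemp, Liberation of projections, {\it J.\ Funct.\ Anal.} 266 (2014), 1988--2052.
\bibitem{H1} T.~Hamdi, Liberation, free mutual information and orbital free entropy, {\it Nagoya Math.\ J.} 239 (2020); arXiv:1702.05783.
\bibitem{H2} T.~Hamdi, Free mutual information for two projections, {\it Complex Anal.\ Oper.\ Theory} 12 (2018); arXiv:1710.05986.
\bibitem{HMU} F.~Hiai, T.~Miyamoto and Y.~Ueda, Orbital approach to microstate free entropy, {\it Internat.\ J.\ Math.} 20 (2009), 227--273.
\bibitem{HP} F.~Hiai and D.~Petz, {\it The Semicircle Law, Free Random Variables and Entropy}, Amer.\ Math.\ Soc., 2000.
\bibitem{HU} F.~Hiai and Y.~Ueda, A log-Sobolev type inequality for free entropy of two projections, {\it Ann.\ Inst.\ H.\ Poincar\'e Probab.\ Statist.} 45 (2009), 239--249.
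\bibitem{IU} M.~Izumi and Y.~Ueda, Remarks on free mutual information and orbital free entropy, {\it Nagoya Math.\ J.} 220 (2015), 45--66; arXiv:1306.5372.
\bibitem{J} D.~Jekel, On counterexamples to the unification of free entropy, arXiv:2610.27243.
\bibitem{JP} D.~Jekel and J.~Pi, An elementary proof of the inequality $\chi\le\chi^*$ for conditional free entropy, {\it Doc.\ Math.} 29 (2024).
\bibitem{NS} A.~Nica and R.~Speicher, {\it Lectures on the Combinatorics of Free Probability}, Cambridge Univ.\ Press, 2006.
\bibitem{OAI} OpenAI, A finite-entropy separation of microstates and nonmicrostates free entropy, preprint, September 2026, \texttt{github.com/openai/math}.
\bibitem{SW} T.~Schramm and A.~S.~Wein, Computational barriers to estimation from low-degree polynomials, {\it Ann.\ Statist.} 50 (2022), 1833--1858.
\bibitem{Sp} R.~Speicher, Combinatorial theory of the free product with amalgamation and operator-valued free probability theory, {\it Mem.\ Amer.\ Math.\ Soc.} 132 (1998), no.~627.
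\bibitem{U14} Y.~Ueda, Orbital free entropy, revisited, {\it Indiana Univ.\ Math.\ J.} 63 (2014), 551--577.
\bibitem{U17} Y.~Ueda, A remark on orbital free entropy, {\it Arch.\ Math.} 108 (2017); arXiv:1610.04118.
\bibitem{U26} Y.~Ueda, Matrix liberation process III: Unitary Brownian motion and martingale analysis, arXiv:2603.25294.
\bibitem{V3} D.~Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory III, {\it Geom.\ Funct.\ Anal.} 6 (1996), 172--199.
\bibitem{V98} D.~Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, {\it Internat.\ Math.\ Res.\ Notices} (1998), 41--63.
\bibitem{V6} D.~Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory VI, {\it Adv.\ Math.} 146 (1999), 101--166.
\end{thebibliography}

\end{document}
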